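# Strong orientation data for 3-Calabi–Yau categories, and Calabi–Yau orientations for curve counting

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the moduli stack of objects in a 3-Calabi–Yau category, over an algebraically closed field of characteristic not 2, always admits strong orientation data. The data can be chosen commutative up to an explicit sign. In particular, every complex projective Calabi–Yau threefold has an associative cohomological Hall algebra. We also prove the conjectures of Maulik–Toda and Toda that moduli of one-dimensional sheaves have Calabi–Yau orientations. The proofs of these conjectures use the Hartogs step of Levine's orientation of the Hilbert scheme of points.

## 1. Introduction

On a moduli stack $M$ of objects in a 3-Calabi–Yau category, put
$$L(E,F)=\det R\mathrm{Hom}(E,F),\qquad K(E)=L(E,E).$$
An *orientation* is a square root $Q$ of $K$. Serre duality gives $K(E\oplus F)\cong K(E)\otimes K(F)\otimes L(E,F)^{\otimes2}$. *Orientation data*, introduced by Kontsevich and Soibelman [KS], is an orientation for which this isomorphism has a square root
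$$\xi_{E,F}:Q(E)\otimes Q(F)\otimes L(E,F)\to Q(E\oplus F).$$
*Strong* orientation data includes an associative choice of $\xi$.

### Previous results

Nekrasov and Okounkov [NO, §6] proved that a symmetric line bundle on the square of a variety restricts to a square on the diagonal. This gives orientations, but does not address direct sums.

Joyce and Upmeier [JU] used gauge theory to construct orientation data for complex projective Calabi–Yau threefolds, and for noncompact ones with a spin compactification. They identified an obstruction to making it strong [JU, Theorem 3.10], and left its vanishing open.

Kinjo, Park and Safronov [KPS], and independently Descombes [De], constructed cohomological Hall algebras assuming strong orientation data. Such data is constructed in [KPS] for deformed 3-Calabi–Yau completions and for local systems on spin 3-manifolds. For compact Calabi–Yau threefolds they write that "it is not known at present if the compatibility isomorphisms can be chosen to be associative". The PBW theorem of Bu, Davison, Ibáñez Núñez, Kinjo and Pădurariu needs *commutative* orientation data, whose existence on such threefolds is also left open [BDIKP, §10.2].

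A second problem concerns Gopakumar–Vafa invariants. Their definition by Maulik and Toda [MT] requires a *Calabi–Yau orientation*: one that is trivial locally over the Chow variety. They conjecture that it always exists. Toda [To] conjectures that $K$ is trivial locally over the Chow variety on stacks of one-dimensional sheaves. The known cases include smooth curves [MT] and local surfaces [To, Theorem 1.6].

### New results

**Theorem A.** *Let $k$ be algebraically closed of characteristic not 2, and let $M$ be a 3-Calabi–Yau moduli problem over $k$ (§2.1). Let $\chi$ be the Euler form on the monoid $\Gamma=\pi_0(M)$. Choose a biadditive $b:\Gamma\times\Gamma\to\mathbb Z/2$ with*
$$b(\alpha,\beta)+b(\beta,\alpha)\equiv\chi(\alpha,\beta)\pmod 2;$$
*such a $b$ always exists. Then $M$ admits strong orientation data which is $b$-commutative (Definition 3). If $\chi=0$, taking $b=0$ gives commutative orientation data.*

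*Moreover, every orientation for which some $\xi$ exists, such as that of [JU], underlies such data.*

The theorem covers every 3-Calabi–Yau dg category of finite type over $\mathbb C$. It also covers compactly supported sheaves and complexes on every smooth quasi-projective Calabi–Yau threefold, with no condition on a compactification.

Thus the orientation hypothesis in the main theorem of [KPS] can always be met. In particular, **coherent sheaves on any complex projective Calabi–Yau threefold have an associative cohomological Hall algebra**. Likewise, the orientation hypothesis in the PBW theorem of [BDIKP] can be met whenever $\chi$ vanishes on $M$.

The next two theorems are over $\mathbb C$. We write $\pi$ for the map sending a sheaf of dimension at most one to its one-cycle in $\mathrm{Chow}(X)$.

**Theorem B.** *Let $X$ be a smooth quasi-projective threefold, and $M$ the reduced stack of properly supported coherent sheaves of dimension at most one, not necessarily pure. Every point of $\mathrm{Chow}(X)^2$ has a Zariski neighbourhood $W$ such that $L$ is trivial on $(\pi\times\pi)^{-1}(W)$. In particular, $K$ is trivial Zariski-locally over $\mathrm{Chow}(X)$.*

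**Theorem C.** *Suppose also that $X$ is Calabi–Yau, and polarize a smooth projective compactification. The stack of semistable one-dimensional sheaves of any fixed slope has commutative orientation data with $Q$ trivial Zariski-locally over $\mathrm{Chow}(X)$. In particular, the Maulik–Toda space $\mathrm{Sh}_\beta(X)$ has a global Calabi–Yau orientation.*

So the Maulik–Toda invariants are always defined. The Calabi–Yau hypothesis in [To, Theorems 1.3–1.5] also always holds. Those theorems give independence of the stability condition, independence of the Euler characteristic for primitive cycles, and flop invariance.

### Method

Levine [Le, Proposition 4.2], modifying an argument of Toda, expands $\det R\mathrm{Hom}(I_Z,I_Z)$ bilinearly on the Hilbert scheme of points. He then makes two observations.

1. Serre duality in odd dimension matches the two cross terms, so they contribute a square.
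2. The diagonal term is trivial, because a complex supported in fibrewise codimension two has trivial determinant by Hartogs extension.

For Theorem A we promote Serre duality, which also underlies the first observation, to a symmetric monoidal structure on square roots. The symmetry then forces the associativity obstruction to vanish. For Theorem B we apply the second observation on a space of deformations of the diagonal of $X\times X$. Theorem C combines the two arguments. Unlike Levine's orientation, ours depend on choices and need an algebraically closed field.

## 2. The tensor product of square roots

### 2.1. Setting

A *test scheme* is a nonempty connected reduced affine $k$-scheme of finite type. Products of test schemes are test schemes. A *prestack* is an essentially small category fibred in groupoids over test schemes. A line bundle on a prestack $\mathcal Y$ assigns a line bundle on $S$ to each object of $\mathcal Y(S)$, compatibly with isomorphisms and pullback.

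For an Artin stack locally of finite type, these are the line bundles on the reduced stack, as in [KPS, MT]. For a higher stack we use its 1-truncation, which has the same line bundles. Nothing is lost in Theorem A by reducing: since 2 is invertible, square roots extend uniquely over nilpotent thickenings.

The components of a prestack are its connected components as a category. Every object receives a map from a $k$-point, so a product of connected prestacks is connected.

A **3-Calabi–Yau moduli problem** consists of the following data for each test scheme $S$, compatible with pullback:

- an $\mathcal O(S)$-linear additive category $\mathcal C(S)$;
- a bilinear functor $H:\mathcal C(S)^{op}\times\mathcal C(S)\to D^{\rm perf}(S)$;
- isomorphisms $H(E,F)\cong H(F,E)^\vee[-3]$, natural in $E$ and $F$, such that the pairings $H(E,F)\otimes H(F,E)\to\mathcal O_S[-3]$ are graded symmetric;
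- a full subgroupoid $M(S)$ of the groupoid of objects of $\mathcal C(S)$, containing $0$ and closed under isomorphisms and direct sums.

For example, let $X$ be a smooth quasi-projective threefold with $\Theta^{\otimes2}\cong\omega_X$. Take perfect complexes on $X\times S$ with support proper over $S$, and $H(E,F)=Rp_{S*}R\mathcal Hom(E,F\otimes\Theta)$. The pairing is composition followed by trace. The Calabi–Yau case is $\Theta=\mathcal O_X$.

For a 3-Calabi–Yau dg category of finite type, take the homotopy category of $S$-families of pseudo-perfect modules, with $H=R\mathrm{Hom}$. The pairing is the Serre pairing, which underlies the $(-1)$-shifted symplectic form [BD].

### 2.2. Determinants

Line bundles are $\mathbb Z/2$-graded, and tensor factors are reordered with the Koszul sign. The identification $(\ell\otimes m)^{\otimes2}=\ell^{\otimes2}\otimes m^{\otimes2}$ keeps the two copies of each factor in order. The determinant is a symmetric monoidal functor from perfect complexes and their isomorphisms, under $\oplus$, to graded line bundles [KM].

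Fix a natural isomorphism $\kappa_C:\det(C^\vee[-3])\to\det C$ compatible with direct sums and pullback. On vector bundles the evaluation pairing gives one, and it extends to complexes by [Kn]; see also [KPS, §2]. Any such choice is allowed below.

Put $L(E,F)=\det H(E,F)$ and $K(E)=L(E,E)$. The rank of $H$ defines an antisymmetric biadditive form $\chi$ on $\Gamma$. Duality and $\kappa$ give biadditive isomorphisms
$$s_{E,F}:L(E,F)\to L(F,E).$$

**Lemma 1.** *We have $s_{E,E}=1$ and $s_{F,E}\,s_{E,F}=(-1)^{\chi(E,F)}$.*

*Proof.* Let $C$ be a perfect complex with a perfect symmetric pairing to $\mathcal O[-3]$. The composite $\det C\to\det(C^\vee[-3])\to\det C$ is a unit $u(C)$. It is invariant under isometry, multiplicative for orthogonal sums, and compatible with pullback. We claim that $u(C)=1$.

Test schemes are reduced, so we may work over $k$. There $C$ is an orthogonal sum of complexes $h(k[-j])$ with $j\le1$, where $h(V)=V\oplus V^\vee[-3]$ is hyperbolic. Put $u_j=u(h(k[-j]))$. We use two families over $\mathbb A^1$, on which every unit is constant.

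First take $V=[\mathcal O\xrightarrow{t}\mathcal O]$ in degrees $j-1,j$. Then $h(V)$ is acyclic at $t=1$. Evaluating at $t=0$ gives $u_{j-1}u_j=1$.

Next take the complex with generators $v,w$ in degrees $1,2$, with $dv=tw$ and $\langle v,w\rangle=\langle w,v\rangle=1$. The pairing is symmetric. It is a chain map because it kills $d(v\otimes v)=t(w\otimes v-v\otimes w)$. This complex is acyclic at $t=1$ and equals $h(k[-1])$ at $t=0$. So $u_1=1$, which proves the claim. Hence $s_{E,E}=1$.

Now write $s_{F,E}s_{E,F}=e$, and let $x$ be a local generator of $L(E,F)$. On
$$K(E\oplus F)=K(E)\otimes K(F)\otimes L(E,F)\otimes L(F,E),$$
the map $s_{E\oplus F,E\oplus F}$ fixes the first two factors. It sends $x\otimes sx$ to $sx\otimes ex$, which is $(-1)^{\chi(E,F)}e\,x\otimes sx$ after reordering. This map is the identity, so $e=(-1)^{\chi(E,F)}$. ∎

### 2.3. Roots

The form $\chi$ induces an alternating form on the vector space $\Gamma^{gp}\otimes\mathbb F_2$. Its upper triangular part in an ordered basis is a form $b$ as in Theorem A. Fix any such $b$ and put $q(\alpha)=b(\alpha,\alpha)$. Then
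$$q(\alpha+\beta)=q(\alpha)+q(\beta)+\chi(\alpha,\beta).$$

A *root* of $E\in M_\alpha(S)$ is a line bundle $\ell$ of parity $q(\alpha)$ with an isomorphism $o:\ell^{\otimes2}\to K(E)$. Given roots $\ell$ of $E\in M_\alpha(S)$ and $m$ of $F\in M_\beta(S)$, put
$$\ell*m=\ell\otimes m\otimes L(E,F).$$
This is a root of $E\oplus F$ through the map
$$\ell^{\otimes2}\otimes m^{\otimes2}\otimes L(E,F)^{\otimes2}\xrightarrow{o\otimes o\otimes1\otimes s}K(E)\otimes K(F)\otimes L(E,F)\otimes L(F,E).\tag{1}$$
Put $t_{E,F}=(-1)^{b(\alpha,\beta)}s_{E,F}$. Define $\tau:\ell*m\to m*\ell$ as the Koszul swap of $\ell$ and $m$, tensored with $t_{E,F}$.

**Lemma 2.** *Objects of $M(S)$ equipped with a root form a symmetric monoidal groupoid, with product $*$ and symmetry $\tau$. Forgetting the root is symmetric monoidal.*

*Proof.* Biadditivity identifies every bracketing of $\ell_1*\dots*\ell_n$ with
$$\ell_1\otimes\dots\otimes\ell_n\otimes\det\bigoplus_{i<j}H(E_i,E_j).$$
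Since $s$ is biadditive, the iterated map (1) becomes the product of the maps $o_i$ and the maps $1\otimes s_{E_i,E_j}$ for $i<j$. This does not depend on the bracketing. So we obtain associativity isomorphisms of roots satisfying the pentagon axiom. The unit is the trivial root of $0$.

We check that $\tau$ respects (1). Let $x$ generate $L(E,F)$ locally. For $\ell*m$, the map (1) sends $x\otimes x$ to $x\otimes sx$. For $m*\ell$, it sends $tx\otimes tx=sx\otimes sx$ to $(-1)^{\chi(E,F)}sx\otimes x$, by Lemma 1. These agree after reordering.

The hexagon axiom holds because $t$ is biadditive. Finally $t_{F,E}t_{E,F}=1$, by Lemma 1 and the choice of $b$. ∎

**Definition 3.** *Strong orientation data* consists of a root $Q(E)$ of each $E$ and isomorphisms of roots $\xi_{E,F}:Q(E)*Q(F)\to Q(E\oplus F)$. Both are compatible with isomorphisms and pullback, and
$$\xi_{E,F\oplus G}\circ(1*\xi_{F,G})=\xi_{E\oplus F,G}\circ(\xi_{E,F}*1),\tag{2}$$
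with associators suppressed. The data is *$b$-commutative* if also
$$\xi_{F,E}\circ\tau=Q(\mathrm{sw})\circ\xi_{E,F},\tag{3}$$
where $\mathrm{sw}:E\oplus F\to F\oplus E$ is the swap.

Condition (2) is the associativity required in [KPS]. When $\chi=0$ and $b=0$, conditions (2) and (3) make the isomorphisms $Q(E_1)*\dots*Q(E_n)\to Q(\bigoplus E_i)$ equivariant for all permutations. This gives the commutativity required in [BDIKP].

*Remark on conventions.* Suppose (1) is multiplied by a symmetric 2-cocycle of signs on $\Gamma$. The cocycle defines a commutative extension of $\Gamma$ by $k^\times$. The divisible group $k^\times$ injects into the group completion of this extension, so the extension splits. The cocycle is therefore the coboundary of some $\lambda:\Gamma\to k^\times$, and rescaling $o$ by $\lambda$ absorbs the change.

## 3. Existence of square roots

Part (b) below extends [NO, Lemma 6.1] from varieties to prestacks. The idea of its proof is theirs.

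**Lemma 4.** *Let $\mathcal Y$ and $\mathcal Y'$ be connected prestacks.*

*(a) The group $H^1(\mathcal Y,\mu_2)$ is profinite, pullback maps are continuous, and*
$$H^1(\mathcal Y\times\mathcal Y',\mu_2)=H^1(\mathcal Y,\mu_2)\oplus H^1(\mathcal Y',\mu_2).$$

*(b) If a line bundle $\mathcal L$ on $\mathcal Y\times\mathcal Y$ is isomorphic to its pullback by the swap, then $\Delta^*\mathcal L$ has a square root.*

*Proof.* Let $\Lambda$ be $\mathbb Z/2$ or $\mathbb Z/4$, and identify $\mu_4$ with $\mathbb Z/4$. For test schemes, $R\Gamma_{\text{ét}}(S,\Lambda)$ is perfect and satisfies the Künneth formula [SGA4½, Th. finitude]. Put
$$C_\bullet(\mathcal Y,\Lambda)=\operatorname*{hocolim}_{S\to\mathcal Y}R\Gamma_{\text{ét}}(S,\Lambda)^\vee.$$
The dual of this complex computes $H^*(\mathcal Y,\Lambda)$. Its homology vanishes in negative degrees, and $H_0=\Lambda$.

We have $C_\bullet(\mathcal Y\times\mathcal Y')\simeq C_\bullet(\mathcal Y)\otimes^L C_\bullet(\mathcal Y')$, compatibly with the swap. Indeed, this holds for test schemes, and both sides preserve homotopy colimits of presheaves of spaces in each variable. Since $H^i(\mathcal Y,\mathbb F_2)=\mathrm{Hom}(H_i(\mathcal Y,\mathbb F_2),\mathbb F_2)$, part (a) follows.

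For (b), let $x=c_1(\mathcal L)\in H^2(\mathcal Y\times\mathcal Y,\mathbb Z/4)$, with reduction $\bar x$ modulo 2. Both are invariant under the swap. By the Kummer sequence it suffices to show that $\Delta^*\bar x=0$.

Every $u\in H_1(\mathcal Y,\mathbb F_2)$ lifts to some $\tilde u\in H_1(\mathcal Y,\mathbb Z/4)$, because $2:H_0(\mathcal Y,\mathbb F_2)\to H_0(\mathcal Y,\mathbb Z/4)$ is injective. The swap negates $\tilde u\times\tilde u$. Thus $2\langle x,\tilde u\times\tilde u\rangle=0$ in $\mathbb Z/4$, and so $\langle\bar x,u\times u\rangle=0$.

For $z\in H_2(\mathcal Y,\mathbb F_2)$, the Künneth formula gives
$$\Delta_*z=z\times1+w+1\times z,$$
where $w\in H_1\otimes H_1$ is a symmetric tensor. Over $\mathbb F_2$ every symmetric tensor is a sum of tensors $u\otimes u$, so $\bar x$ kills $w$. By invariance, $\bar x$ takes equal values on the other two terms. Hence $\langle\Delta^*\bar x,z\rangle=0$ for all $z$. ∎

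## 4. Proof of Theorem A

### Step 1. Roots compatible with direct sums

Let $R_\alpha$ be the set of isomorphism classes of roots of the universal object on $M_\alpha$. It is nonempty, by Lemma 4(b) applied to $L$. It is a torsor under $H^1(M_\alpha,\mu_2)$, hence a compact Hausdorff space.

The classes of roots of $E\oplus F$ on $M_\alpha\times M_\beta$ form a torsor under $H^1(M_\alpha\times M_\beta,\mu_2)$. By Lemma 4(a), each is $\rho_1*\rho_2$ for a unique pair $(\rho_1,\rho_2)\in R_\alpha\times R_\beta$.

For $\rho\in R_{\alpha+\beta}$, write $\oplus^*\rho=\rho_1*\rho_2$ and put $r_{\alpha,\beta}(\rho)=\rho_1$. The map $r_{\alpha,\beta}:R_{\alpha+\beta}\to R_\alpha$ is continuous, since it is equivariant for a pullback map on $H^1$. The symmetry in Lemma 2 gives
$$\oplus^*\rho=r_{\alpha,\beta}(\rho)*r_{\beta,\alpha}(\rho).\tag{4}$$
The unit and associativity in Lemma 2, with uniqueness of the factors, give
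$$r_{\alpha,0}=1,\qquad r_{\alpha,\beta}\circ r_{\alpha+\beta,\gamma}=r_{\alpha,\beta+\gamma}.$$

So $R$ is a contravariant functor on the category with object set $\Gamma$ and arrows $\beta:\alpha\to\alpha+\beta$. This category is filtered. Any two objects map to their sum. Two parallel arrows $\beta,\beta'$ out of $\alpha$ become equal after composing with the arrow labelled $\alpha$, since $\beta+\alpha=\beta'+\alpha$.

A cofiltered limit of nonempty compact Hausdorff spaces is nonempty. Choose a point of $\varprojlim R_\alpha$ and representatives $Q_\alpha$. By (4), there are isomorphisms of roots
$$\xi_{\alpha,\beta}:Q_\alpha*Q_\beta\to\oplus^*Q_{\alpha+\beta}.$$
Conversely, any orientation admitting some $\xi$ gives a point of this limit, once it is assigned the parity $q$. The remaining steps apply to every point of the limit.

### Step 2. The signs

Each $\xi_{\alpha,\beta}$ is unique up to one sign, since $M_\alpha\times M_\beta$ is connected. Identify $Q(0)$ with the trivial root. Normalize $\xi_{0,\alpha}$ and $\xi_{\alpha,0}$ to be the unit constraints at the zero object.

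By connectedness, the left sides of (2) and (3) equal the right sides multiplied by signs $a(\alpha,\beta,\gamma)$ and $c(\alpha,\beta)$, respectively.

Let $\mathcal P$ be the groupoid with object set $\Gamma$ whose only morphisms are automorphisms $\pm1$. Define a tensor product by adding objects and multiplying signs. Give it the associator $a$ and the symmetry $c$.

Then $\mathcal P$ is symmetric monoidal. Indeed, at $k$-points, $\xi$ transports the constraints of Lemma 2 to $a$ and $c$ times $Q$ of the constraints of $M(k)$. The pentagon, hexagon and symmetry axioms hold both in Lemma 2 and in $M(k)$. So they hold for $a$ and $c$.

We claim that
$$c(\alpha,\alpha)=1.\tag{5}$$
Evaluate (3) at $E=F\in M_\alpha(k)$. By Lemma 1, $\tau$ acts on $Q(E)*Q(E)$ as
$$(-1)^{q(\alpha)}(-1)^{b(\alpha,\alpha)}s_{E,E}=1.$$
The group $GL_2$ acts on $E\oplus E$, so it acts on the line $Q(E\oplus E)$ by a character $\det^n$. It then acts on $K(E\oplus E)$ by $\det^{2n}$. Scalars act trivially on $H(E\oplus E,E\oplus E)$, so $n=0$. Since $\mathrm{sw}\in GL_2(k)$, we get $Q(\mathrm{sw})=1$. This proves (5).

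### Step 3. Removing the signs

Regard $\Gamma$ as a discrete symmetric monoidal category. A symmetric monoidal functor $\Gamma\to\mathcal P$ that is the identity on objects is exactly a system of signs $\varepsilon(\alpha,\beta)$ for which $\varepsilon\xi$ satisfies (2) and (3). We construct one. The argument is a version for monoids of Deligne's splitting of strictly commutative Picard groupoids [SGA4, XVIII, §1.4].

Let $\Phi$ be the free commutative monoid on the set $\Gamma$, with its surjection $p:\Phi\to\Gamma$. By (5), permutations of equal entries act trivially on tensor products in $\mathcal P$. By Mac Lane's coherence theorem, the tensor product of an unordered list of objects is therefore defined up to canonical isomorphism. This gives a symmetric monoidal functor $P:\Phi\to\mathcal P$ lifting $p$.

For $u,v\in\Phi$ with $p(u)=p(v)$, let $I(u,v)$ be the two-element set of isomorphisms $P(u)\to P(v)$. Tensor product gives associative and commutative operations
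$$I(u,v)\times I(u',v')\to I(u+u',v+v').$$
Let $\tilde J$ be the quotient of $\coprod I(u,v)$ obtained by identifying $f$ with $f\otimes1_{P(w)}$ for all $w$. It is a commutative monoid.

Put $J=\ker(\Phi^{gp}\to\Gamma^{gp})$. Sending $I(u,v)$ to $u-v$ defines a surjection $\tilde J\to J$. The pairs $(u,v)$ with a given difference form a directed set under $(u,v)\le(u+w,v+w)$, and the transition maps between the sets $I(u,v)$ are bijections. So each fibre of $\tilde J\to J$ is a $\{\pm1\}$-torsor. Hence $\tilde J$ is an abelian group, an extension of $J$ by $\{\pm1\}$.

The group $J$ is a subgroup of a free abelian group, so it is free and the extension splits. A splitting selects elements $f_{u,v}\in I(u,v)$ with
$$f_{u,u}=1,\qquad f_{u,v}\otimes f_{u',v'}=f_{u+u',v+v'}.$$
For $f\in I(u,v)$ and $g\in I(v,w)$, commutativity gives
$$f\otimes g=(1_{P(v)}\otimes g)\circ(f\otimes1_{P(v)})=(g\circ f)\otimes1_{P(v)}.$$
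Therefore $f_{v,w}\circ f_{u,v}=f_{u,w}$.

So the $f_{u,v}$ identify all the objects $P(u)$ over a given element of $\Gamma$, transitively and compatibly with tensor product. Thus $P$ descends to the required functor $\Gamma\to\mathcal P$. This proves Theorem A. ∎

## 5. Proof of Theorem B

Now $k=\mathbb C$. Passing to a smooth compactification does not change $R\mathrm{Hom}$ between properly supported sheaves. So we may assume that $X$ is connected and projective.

The cycle map $\pi$ is a morphism on the reduced stack; see [To, §2.2]. We write $|z|$ for the support of a cycle $z$. The incidence set $\{(z,x):x\in|z|\}$ is closed in $\mathrm{Chow}(X)\times X$. For a related result on descending incidence line bundles from Hilbert schemes to Chow varieties, see [Ro].

The first lemma is Levine's extension principle [Le, Lemma 2.3 and Proposition 2.4], in the form we need.

**Lemma 5.** *Let $S$ be of finite type, $Y$ a smooth variety, and $\Omega\subset S\times Y$ open. Let $C$ be a perfect complex on $\Omega$ whose support has codimension at least two in every fibre over $S$. Then the canonical trivialization of $\det C$ off the support extends uniquely to $\Omega$. The extension is compatible with isomorphisms of $C$ and base change in $S$.*

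*Proof.* Let $x$ be a point of the support, lying over $s\in S$. By flatness and regularity of the fibre,
$$\operatorname{depth}\mathcal O_{\Omega,x}=\operatorname{depth}\mathcal O_{S,s}+\dim\mathcal O_{\Omega_s,x}\ge2.$$
So sections of line bundles extend uniquely across the support. Apply this to the trivialization and to its inverse. The compatibilities follow from uniqueness. ∎

By constructibility of fibre dimension, the hypothesis can be checked over closed points of $S$.

The second lemma uses iterated linear projections, as in Chow's moving lemma; compare [FL].

**Lemma 6.** *There are a smooth irreducible variety $Y$ and a perfect complex $D$ on $X\times X\times Y$ such that:*

1. *$[D_y]=[\mathcal O_\Delta]$ in $K_0(X\times X)$ for every $y\in Y(\mathbb C)$;*
2. *for all $x,x'\in X(\mathbb C)$, the set $\{y:(x,x')\in\operatorname{supp}D_y\}$ has codimension at least three.*

*Proof.* Embed $X$ in a projective space. Let $V$ be the variety of quadruples of linear forms with no common zero on $X$. It is a nonempty open subset of an affine space. Each $f\in V$ defines a finite flat map $f:X\to\mathbb P^3$.

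For $g\in GL_4$, let $A_{f,g}$ be the pullback under $f\times f$ of the structure sheaf of the graph of $g$. It is supported where $f(x')=gf(x)$. Its class is independent of $g$, because $GL_4$, acting on one factor, acts trivially on $K_0(\mathbb P^3\times\mathbb P^3)$.

Let $B_f$ be the kernel of the surjection $A_{f,1}\to\mathcal O_\Delta$. If $(x,x')\in\operatorname{supp}B_f$, then $f(x)=f(x')$. If moreover $x=x'$, then $f$ is ramified at $x$.

Put $Y=(V\times GL_4)^3$. For $y=(f_i,g_i)_{i=1}^3$ write $A_i=A_{f_i,g_i}$ and $B_i=B_{f_i}$. Let $\star$ denote convolution of kernels, read from left to right, and set
$$D_y=A_1\oplus(B_1\star A_2)[1]\oplus(B_1\star B_2\star A_3)\oplus(B_1\star B_2\star B_3)[1].$$
The same derived pullbacks, cones and convolutions over $Y$ define a perfect complex $D$ with these fibres. The unit for convolution is $[\mathcal O_\Delta]=[A_i]-[B_i]$. Substituting this identity for $i=1,2,3$ in turn gives property 1.

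Fix $x,x'$. Define finite sets $\Sigma_1=\{x\}$ and $\Sigma_{j+1}=f_j^{-1}f_j(\Sigma_j)$. The set $\Sigma_j$ depends only on $f_1,\dots,f_{j-1}$. If $(x,x')\in\operatorname{supp}D_y$, then one of the following holds:

- (i) $g_jf_j(w)=f_j(x')$ for some $j$ and some $w\in\Sigma_j$;
- (ii) $f_j(w)=f_j(x')$ for some $j$ and some $w\in\Sigma_j$ with $w\ne x'$;
- (iii) $f_1,f_2,f_3$ are all ramified at $x$.

Indeed, the first three summands give (i). The last gives a chain $x=x_0,x_1,x_2,x_3=x'$ with $(x_{j-1},x_j)\in\operatorname{supp}B_j$. A constant chain gives (iii). Otherwise the last nonconstant step gives (ii).

With the other parameters fixed, (i) has codimension three in $g_j$, since $GL_4$ acts transitively on $\mathbb P^3$. Condition (ii) has codimension three in $f_j$, since linear forms take independent values at two distinct points. Condition (iii) imposes a proper closed condition on each of the three $f_j$. This proves property 2. ∎

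*Proof of Theorem B.* For a perfect complex $A$ on $X\times X$, define a line bundle on $M\times M$ by
$$\lambda_A(E,F)=\det Rp_*(p_1^*E^\vee\otimes p_2^*F\otimes A).$$
Here $p$ is the projection along $X\times X$, and all operations are derived. The map $A\mapsto\lambda_A$ induces a homomorphism $K_0(X\times X)\to\mathrm{Pic}(M\times M)$, and $\lambda_{\mathcal O_\Delta}=L$. So $L\cong\lambda_{D_y}$ for every $y\in Y(\mathbb C)$.

By Lemma 6 and a dimension count, every nonempty closed $T\subset X\times X$ satisfies
$$\operatorname{codim}_Y\{y:T\cap\operatorname{supp}D_y\ne\emptyset\}\ge3-\dim T.\tag{6}$$
Given cycles $z_0,z_0'$, we can therefore choose $y_0$ such that $\operatorname{supp}D_{y_0}$ misses $|z_0|\times|z_0'|$. Since $X$ is proper, the set
$$W=\{(z,z'):(|z|\times|z'|)\cap\operatorname{supp}D_{y_0}=\emptyset\}$$
is an open neighbourhood of $(z_0,z'_0)$.

Let $(E,F)$ be an $S$-point of $(\pi\times\pi)^{-1}(W)$. The set
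$$\Omega=\{(s,y):(|\pi(E_s)|\times|\pi(F_s)|)\cap\operatorname{supp}D_y=\emptyset\}$$
is open in $S\times Y$ and contains $S\times\{y_0\}$. On $\Omega$ consider the perfect complex
$$C=Rp_*(p_1^*E^\vee\otimes p_2^*F\otimes D).$$
It is acyclic at $(s,y)$ unless $\operatorname{supp}D_y$ meets $\operatorname{supp}E_s\times\operatorname{supp}F_s$.

That product is the union of $|\pi(E_s)|\times|\pi(F_s)|$ and a closed set of dimension at most one, which comes from isolated points of the supports. On $\Omega$ the first part is avoided. By (6), the support of $C$ therefore has codimension at least two in every fibre of $\Omega\to S$.

Lemma 5 now trivializes $\det C$ on $\Omega$. Restricting to $S\times\{y_0\}$ trivializes $\lambda_{D_{y_0}}(E,F)$. These trivializations are compatible with isomorphisms and base change. So $L\cong\lambda_{D_{y_0}}$ is trivial on the stack $(\pi\times\pi)^{-1}(W)$. Restricting to the diagonal gives the statement for $K$. ∎

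## 6. Proof of Theorem C

Let $N$ be the reduced stack of semistable one-dimensional sheaves of the given slope supported in $X$, together with $0$. It is closed under direct sums. By Riemann–Roch its Euler form vanishes, so we take $b=0$.

Each component $N_\alpha$ is of finite type, so the set $R_\alpha$ of §4 is finite. Let $R^{CY}_\alpha\subset R_\alpha$ consist of the roots whose line bundle is trivial Zariski-locally over $\mathrm{Chow}(X)$.

*The set $R^{CY}_\alpha$ is nonempty.* Semistable sheaves with fixed Hilbert polynomial on the compactification have a projective good moduli space [HL, Chapter 4]. Since they are pure, being supported in $X$ is a condition on their cycle. Thus the good moduli space of $N_\alpha$ is proper over $\mathrm{Chow}(X)$. Stein factorization gives
$$N_\alpha\xrightarrow{h}T\to\mathrm{Chow}(X),$$
with $h_*\mathcal O=\mathcal O$ and $T$ finite over $\mathrm{Chow}(X)$. By the Künneth formula, $(h\times h)_*\mathcal O=\mathcal O$.

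By Theorem B, $L$ is trivial locally over $T\times T$. Hence $L_T=(h\times h)_*L$ is a line bundle whose pullback is $L$. Serre duality makes $L_T$ symmetric. By Lemma 4(b), $\Delta^*L_T$ has a square root on $T$. Since $T$ is finite over $\mathrm{Chow}(X)$, every line bundle on $T$ is trivial locally over $\mathrm{Chow}(X)$. So the pullback of this square root lies in $R^{CY}_\alpha$.

*The maps $r_{\alpha,\alpha'}$ preserve these subsets.* Fix $F_0\in N_{\alpha'}(\mathbb C)$ and $\rho\in R^{CY}_{\alpha+\alpha'}$. The line bundle underlying $r_{\alpha,\alpha'}(\rho)$ is isomorphic to
$$E\mapsto\rho(E\oplus F_0)\otimes L(E,F_0)^{-1}.$$
The first factor is trivial locally over $\mathrm{Chow}(X)$, because adding the cycle $\pi(F_0)$ is continuous. The second is so by Theorem B.

Hence $\varprojlim R^{CY}_\alpha$ is a cofiltered limit of nonempty finite sets, and is nonempty. Applying Steps 2 and 3 of §4 to one of its points gives the required commutative orientation data.

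Finally, $\mathrm{Sh}_\beta(X)$ is the fine moduli space of stable sheaves with class $\beta$ and Euler characteristic one. For the appropriate slope, $\mathrm{Sh}_\beta(X)^{red}\times B\mathbb G_m$ is open and closed in $N$. The group $\mathbb G_m$ acts with weight zero on $K$, and hence on $Q$. So $Q$ descends to a Calabi–Yau orientation of $\mathrm{Sh}_\beta(X)$. ∎
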